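\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{defn}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pu}{\mathcal{M}^+}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}[1]{\operatorname{#1}}

\begin{document}

\title{Multivalued solutions to quasilinear elliptic equations without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The branched $q$-valued solutions to the Dirichlet problem constructed in \cite{SW1,Kru,FMM} all come from boundary data with a finite symmetry group. We construct $C^{1,\mu}$ $q$-valued solutions to the minimal surface equation and other quasilinear elliptic equations, for every $q$ and in every dimension, with neither symmetry nor smallness of the data. The branch set is not prescribed. The hypothesis concerns only the order in which the sheets of the data lie over one another, and it is necessary for two-valued harmonic functions on the disk with transverse data. We apply Perron's method to maps into a Euclidean building and prove a $C^{1,\mu}$ estimate for the resulting solutions.
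\end{abstract}

\section{Introduction}

Simon and Wickramasekera \cite{SW1} obtained branched minimal hypersurfaces by solving a Dirichlet problem for $q$-valued functions on the cylinder $\mathcal C=B^2_1(0)\times\R^{n-2}$. Krummel \cite{Kru} extended this to a wide class of equations $D_iA^i(Du)+B(u,Du)=0$. In both papers the data must be invariant under a rotation of order $k>q$. The symmetry pins the branch set to the axis and removes the terms of order $|x|^{j/q}$, $0<j<q$, which would make the gradient unbounded. The recent constructions of Franceschini, Mazzeo and Minter \cite{FMM} also rest on a finite symmetry group. Those authors observe that without symmetry one faces a free boundary problem of codimension two, and they leave open the construction of branch sets that are not linear.

We solve this free boundary problem, on convex domains and for the equations of \cite[Theorem 3]{Kru}, whenever the data admit a combinatorial structure that we call a framing (Theorem \ref{main}). On the cylinder this replaces $k$-fold symmetry by the existence of $k$ peaks (Theorem \ref{peaks}), a condition that is open in $C^0$ and allows arbitrarily large data. Arbitrary data on the cylinder become framed after one single-valued sheet is added (Corollary \ref{extra}). We also obtain two-valued minimal graphs over a ball whose branch set is compact and contains a sphere (Corollary \ref{sphere}). For harmonic functions, compact branch sets were found by Yan \cite{Yan}, and deformations of nondegenerate branch sets were studied by Donaldson \cite{Don}.

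Some hypothesis on the data is unavoidable (Corollary \ref{sharp}). We show that ours holds on a full neighborhood of the symmetric data in the cases listed in Corollary \ref{sym}, but not that every symmetric datum is framed, so \cite[Theorem 3]{Kru} is not formally contained in our result. We do not treat systems. Our exponent $\mu$ is not explicit, whereas every $\mu<1/q$ is obtained in \cite{Kru}. With a free branch set and $n,q\ge3$, the best exponent is unknown even for harmonic functions \cite{Sta}.

The difficulty is that two $q$-valued functions with different branch sets cannot be compared sheet by sheet. We therefore lift $q$-tuples to \emph{weights}, that is, real filtrations of a $q$-dimensional vector space. Weights form a Euclidean building (compare \cite{GI}). Any two of them are diagonal in a common basis, which pairs their values, and the maximum of two weights is a weight. Perron's method therefore applies. For regularity we double the variables, as in Ishii and Lions \cite{IL}, and show that at each scale a solution either splits into solutions of lower rank or becomes flatter.

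For the Laplace equation the interior theory is close to that of harmonic maps into buildings, due to Gromov and Schoen \cite{GS}, and our splitting lemma is an analogue of their theorem on effectively contained subcomplexes. For $q=2$ our differential inequalities correspond to those of the segregation problems in \cite{CTV,CL}. Buildings were related to branched covers in \cite{KNPS}, and framings are a version of Stokes filtrations and of the sheaves of \cite{STZ}. The $C^{1,\alpha}$ theorems for $q$-valued stationary graphs in \cite{Luc,Sta} assume small slope or $C^1$ regularity. Theorem \ref{regularity} assumes neither and needs no variational structure.

\section{Preliminaries and statement of main results}

Throughout, $n\ge2$, $B_r(X_0)$ is an open ball in $\R^n$, and $B_r=B_r(0)$. The domain is $\Omega=\Omega'\times\R^{n-m}$, where $2\le m\le n$ and $\Omega'\subset\R^m$ is bounded, open, convex and of class $C^2$. Balls and the cylinder $\mathcal C$ are examples.

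Let $\mathcal A_q(\R^k)$ be the space of unordered $q$-tuples in $\R^k$ with its usual metric. A map $\tilde u$ into $\mathcal A_q(\R)$ has \emph{jet} $\{(a_l,P_l)\}_{l=1}^q$ at $X$ if $\tilde u(X+h)$ is within $o(|h|)$ of $\{a_l+P_l\cdot h\}$. It is of class $C^1$ or $C^{1,\mu}$ if the jet exists everywhere and is continuous or locally $\mu$-H\"older continuous, respectively. The \emph{branch set} $\mathcal B_{\tilde u}$ consists of the interior points having no neighborhood on which $\tilde u=\{u_1,\dots,u_q\}$ with single-valued $u_l\in C^1$.

We consider the operator
\[
Qu=D_iA^i(Du)+B(u,Du)
\]
under the hypotheses of \cite[Theorem 3]{Kru}, with the rotational invariance of $A$ and $B$ omitted. Thus $A\in C^2(\R^n;\R^n)$, $B\in C^1(\R\times\R^n)$, $B(z,P)$ is non-increasing in $z$, and
\begin{equation}\label{structure}
\begin{gathered}
\lambda(P)|\eta|^2\le D_{P_j}A^i(P)\eta_i\eta_j\le\Lambda(P)|\eta|^2,\qquad B(z,P)\op{sgn}z\le\beta_0\lambda(P)(|P|+1),\\
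\Lambda(P)+|B(z,P)|\le\beta_0\lambda(P)|P|^2\quad\text{if }|P|\ge1,
\end{gathered}
\end{equation}
with $\lambda,\Lambda$ positive and continuous and $\beta_0$ constant. The minimal surface operator is an example.

\emph{Boundary data} consist of a $q$-sheeted covering $\Gamma\to\partial\Omega$ and a function $\varphi$ on $\Gamma$ with finite $C^2$ norm. Locally $\varphi$ is given by $q$ \emph{sheets} $\varphi_1,\dots,\varphi_q$ on $\partial\Omega$, and we put $\tilde\varphi=\{\varphi_1,\dots,\varphi_q\}$. The data are \emph{transverse} at $X_0$ if no two sheets have both the same value and the same tangential gradient at $X_0$.

Let $V$ be a vector space of dimension $q$ over a finite field $\F$.

\begin{defn}
A \emph{weight} on $V$ is a function $N:V\setminus\{0\}\to\R$, $v\mapsto N_v$, extended by $N_0=-\infty$, such that $\{v:N_v\le t\}$ is a subspace for every $t\in\R$. For $\xi\in V^*\setminus\{0\}$ we put $N^\xi=\min\{N_v:\xi(v)\ne0\}$.
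\end{defn}

Weights are ordered pointwise. They are closed under bounded suprema, addition of constants and multiplication by positive numbers. We write
\[
\tau(N,M)=\max_{v\ne0}(N_v-M_v),\qquad\|N-M\|=\max_{v\ne0}|N_v-M_v|.
\]
A basis $E=(e_l)$ and real numbers $t_l$ define the weight $[E;t_l]$ whose value at $\sum c_le_l$ is $\max\{t_l:c_l\ne0\}$. If $N=[E;t_l]$, we say that $E$ is \emph{adapted} to $N$ and put $\op{spec}N=\{t_1,\dots,t_q\}$. The $l$-th smallest element of $\op{spec}N$ is the least $t$ with $\dim\{v:N_v\le t\}\ge l$. It is therefore independent of $E$ and $1$-Lipschitz in $N$. Since any two flags of subspaces are spanned by subsets of one basis, \emph{any two weights have a common adapted basis}. For every basis $E$, with dual basis $E^*=(e_l^*)$,
\begin{equation}\label{sandwich}
[E;N^{e_l^*}]\le N\le[E;N_{e_l}],
\end{equation}
and $N^{e_l^*}=N_{e_l}$ for all $l$ exactly when $E$ is adapted. The \emph{dual} $\xi\mapsto-N^\xi$ of $N=[E;t_l]$ is $[E^*;-t_l]$, so duality is a bijection between weights on $V$ and weights on $V^*$.

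\begin{defn}\label{framing}
A \emph{framing} of the data is a map $\Phi$ from $\partial\Omega$ to the weights on some $V$ with the following property. There is $r_0>0$ such that on each set $\partial\Omega\cap B_{r_0}(X_0)$ we have $\Phi(X)=[E;\varphi_l(X)]$ for a basis $E$ depending only on $X_0$. Data admitting a framing are \emph{framed}.
\end{defn}

\begin{thm}\label{main}
Let $Q$ and $\Omega$ be as above and let $\varphi$ be framed. There are $\mu\in(0,1)$ and a bounded Lipschitz map $\tilde u:\overline\Omega\to\mathcal A_q(\R)$, equal to $\tilde\varphi$ on $\partial\Omega$, with the following properties.
\begin{enumerate}
\item[(a)] $\tilde u\in C^{1,\mu}(\Omega;\mathcal A_q(\R))$ and $\mathcal B_{\tilde u}$ is nowhere dense. On each simply connected open subset of $\Omega\setminus\mathcal B_{\tilde u}$, $\tilde u$ consists of $q$ single-valued $C^2$ solutions of $Qu=0$.
\item[(b)] The equation holds across the branch set: if $u_1\le\dots\le u_q$ are the values of $\tilde u$, then for all $\zeta\in C^1_c(\Omega\times\R)$,
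\begin{equation}\label{weak}
\int_\Omega\sum_{l=1}^q\Big(A(Du_l)\cdot D\big(\zeta(X,u_l)\big)-B(u_l,Du_l)\zeta(X,u_l)\Big)=0.
\end{equation}
\item[(c)] Near each point of $\partial\Omega$ where $\varphi$ is transverse, $\tilde u$ consists of $q$ single-valued solutions that are $C^{1,\mu}$ up to $\partial\Omega$ and have boundary values $\varphi_1,\dots,\varphi_q$. In particular $\tilde u\in C^{1,\mu}(\overline\Omega;\mathcal A_q(\R))$ if $\varphi$ is transverse everywhere.
\item[(d)] For the minimal surface operator, the graph of $\tilde u$ is a stationary varifold in $\Omega\times\R$.
\end{enumerate}
\end{thm}

Luchese's preprint \cite{Luc} shows that the branch set of a $C^{1,\mu}$ $q$-valued function with stationary graph has Hausdorff dimension at most $n-2$. This applies in case (d). We do not use it in any proof.

Now take $\Omega=\mathcal C$, $q\ge2$ and $\Gamma$ connected, as in \cite{SW1,Kru}. The data are then a function $\varphi(\theta,y)$ on $\R\times\R^{n-2}$ with period $2\pi q$ in $\theta$, and $\tilde\varphi(e^{i\theta},y)=\{\varphi(\theta+2\pi l,y)\}_{l=1}^q$. They are \emph{$k$-fold symmetric} if $\varphi(\theta+2\pi q/k,y)=\varphi(\theta,y)$.

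\begin{thm}\label{peaks}
Suppose there are $\kappa>0$ and continuous functions $\theta_1<\dots<\theta_k<\theta_{k+1}=\theta_1+2\pi q$ of $y$ such that $\theta_{j+1}-\theta_j<2\pi$ and
\begin{equation}\label{peak}
\varphi(\theta_j(y),y)\ge\varphi(\theta_j(y)+2\pi l,y)+\kappa\qquad\text{for }1\le j\le k,\ 1\le l<q,\ y\in\R^{n-2}.
\end{equation}
Then $\varphi$ is framed, so Theorem \ref{main} applies. The branch set of the solution meets every disk $B^2_1(0)\times\{y\}$ along whose boundary $\varphi$ is transverse.
\end{thm}

For example, if $k>q$ is prime to $q$, then \eqref{peak} holds for $\varphi=t\cos(k\theta/q)+\psi(\theta,y)$ whenever $\sup|\psi|<t\sin^2(\pi/q)$.

\begin{cor}\label{sym}
Let $\varphi$ be transverse and $k$-fold symmetric, with $k>q$ prime to $q$. Suppose either that $\varphi$ is independent of $y$, or that $n=3$, $q=2$ and $\varphi$ is periodic in $y$. Then all data sufficiently close to $\varphi$ in the supremum norm are framed.
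\end{cor}

\begin{cor}\label{sharp}
Let $n=q=2$ and let $\varphi$ be transverse data on the connected double cover of the circle. There is a two-valued function of class $C^1$ on $\overline{B_1}$, harmonic off its branch set and equal to $\tilde\varphi$ on $\partial B_1$, if and only if $\varphi$ satisfies the hypothesis of Theorem \ref{peaks}. There is none for $\varphi=\cos(\theta/2)$.
\end{cor}

\begin{cor}\label{extra}
Let $\varphi(\theta,y)$ be arbitrary data on the cylinder and let $t>\sup|\varphi|$. The $(q+1)$-valued data obtained by adding the sheet $t\cos((q+1)\theta)$ are framed.
\end{cor}

\begin{cor}\label{sphere}
Let $n\ge3$ and let $c>0$ be small. There is $\tilde u\in C^{1,\mu}(\overline{B_1};\mathcal A_2(\R))$ with stationary graph and boundary values $\{\pm(X_n^2-c)\}$ whose branch set is a compact subset of $B_1$ containing a round $(n-2)$-sphere.
\end{cor}

The solution in Theorem \ref{main} is the spectrum of a weight-valued solution in the following sense. Scalar subsolutions and supersolutions are continuous and are understood in the viscosity sense \cite{CIL}.

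\begin{defn}
A continuous weight-valued map $N$ is a \emph{subsolution} if $QN_v\ge0$ for all $v\ne0$, a \emph{supersolution} if $QN^\xi\le0$ for all $\xi\ne0$, and a \emph{solution} if it is both. It is \emph{affine} if $N=[E;\ell_l]$ with a fixed basis $E$ and affine functions $\ell_l$.
\end{defn}

For the local theory fix $\Lambda_0\ge1$. For $0\le\beta\le1$, let $\mathcal E(\beta)$ be the class of operators $a^{ij}(Du)D_{ij}u+b(X,u,Du)$ in which $a$ is symmetric and $\Lambda_0$-Lipschitz, $\Lambda_0^{-1}I\le a\le\Lambda_0I$, $|b|\le\beta$, and $b$ is $\beta$-Lipschitz in each of its three arguments.

\begin{thm}\label{regularity}
There are $\mu\in(0,1)$ and $C$, depending only on $n$, $q$, $\F$ and $\Lambda_0$, such that for every $1$-Lipschitz solution $N$ in $B_1$ of an equation in $\mathcal E(1)$ there is an affine map $L$ with
\begin{equation}\label{taylor}
\|N(X)-L(X)\|\le C|X|^{1+\mu}\quad\text{in }B_1.
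\end{equation}
Moreover $\op{spec}N\in C^{1,\mu}(B_1;\mathcal A_q(\R))$.
\end{thm}

\section{Elliptic theory for weight-valued functions}

Let $V=\bigoplus V_j$, with projections $\pi_j$. A weight $N$ induces two weights on $V_j$: the restriction $N|_{V_j}$, and the quotient $(\pi_jN)_w=\min\{N_v:\pi_jv=w\}$. Clearly $\pi_jN\le N|_{V_j}$, and neither operation increases distances. We say that $N$ \emph{splits} if $N_v=\max_jN_{\pi_jv}$ for all $v$. Restrictions of subsolutions are subsolutions. Quotients of supersolutions are supersolutions, because $(\pi_jN)^\xi=N^{\xi\circ\pi_j}$.

\begin{lemma}\label{algebra}
(a) $N$ splits if and only if $\pi_jN=N|_{V_j}$ for all $j$. In particular, if a solution splits on an open set, then its factors $N|_{V_j}$ are solutions there.

(b) If the sets of values of $N$ on the $V_j\setminus\{0\}$ are pairwise disjoint, then $N$ splits.

(c) If all $N_v(X)$ are convex in $X$ and all $M^\xi(Y)$ are concave in $Y$, then $\tau(N(X),M(Y))$ is convex in $(X,Y)$.
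\end{lemma}

\begin{proof}
Part (a) follows from the definitions and $\max_j(\pi_jN)_{\pi_jv}\le N_v\le\max_jN_{\pi_jv}$. Part (b) holds because $N_{v+w}=\max\{N_v,N_w\}$ whenever $N_v\ne N_w$. For (c), let $(X,Y)$ be the midpoint of $(X_+,Y_+)$ and $(X_-,Y_-)$. Write $M(Y_\pm)=[E;m_l^\pm]$ in a common basis. Let $m_l$ be the mean of $m_l^\pm$ and $\bar\tau$ the mean of $\tau(N(X_\pm),M(Y_\pm))$. Then $N_{e_l}(X)\le m_l+\bar\tau$ and $M^{e_l^*}(Y)\ge m_l$. By \eqref{sandwich}, $N(X)\le M(Y)+\bar\tau$.
\end{proof}

Translations, and addition of constants to solutions, preserve $\mathcal E(\beta)$. The rescaling $N(rX)/r$, $r\le1$, takes $\mathcal E(\beta)$ into $\mathcal E(r\beta)$. The transformation
\begin{equation}\label{tilt}
N\mapsto\frac2r\big(N(rX)-rP\cdot X\big),\qquad r\le\tfrac12,\ |P|\le1,
\end{equation}
produces the coefficients $a(P+p/2)$ and $2rb(rX,rP\cdot X+rz/2,P+p/2)$, so it preserves $\mathcal E(\beta)$. Solutions are stable under locally uniform convergence of the maps and the coefficients, by the scalar theory.

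We write $\Pu(S)=\sup\{\op{tr}(\mathbf BS):C^{-1}I\le\mathbf B\le CI\}$ for a suitably large $C=C(n,\Lambda_0)$. We will use the usual Hopf barrier: if $|D\chi|$ is bounded below and $|D^2\chi|$ is bounded above, then for $K$ large in terms of these bounds,
\begin{equation}\label{hopf}
\phi=e^{K\chi}-1\quad\text{satisfies}\quad\Pu(-D^2\phi)\le-1\text{ and }\phi\ge\chi\quad\text{on }\{\chi\ge0\}.
\end{equation}

In Lemmas \ref{sums}--\ref{thin}, $N$ is a subsolution and $M$ a supersolution of the same equation in $\mathcal E(\beta)$, both are $1$-Lipschitz, and
\[
W(X,Y)=\tau(N(X),M(Y)).
\]
Constants depend only on $n$ and $\Lambda_0$. The first lemma replaces the theorem on sums \cite{CIL}. It does not follow directly from the scalar theorem, since the functions $M_v$ need not be supersolutions.

\begin{lemma}\label{sums}
Suppose $\Psi\in C^2$ and $W-\Psi$ has a local maximum at $(X_0,Y_0)$. Put $p=D_X\Psi$ and $p'=-D_Y\Psi$ there. Let $S,T$ be matrices of the same size, with columns $S_k,T_k$, such that $SS^t=a(p)$ and $TT^t=a(p')$. Then at $(X_0,Y_0)$,
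\[
\sum_kD^2\Psi\big[(S_k,T_k),(S_k,T_k)\big]\ge-\beta\big(|X_0-Y_0|+|W|+|p-p'|\big).
\]
\end{lemma}

\begin{proof}
After adding a quartic term to $\Psi$, we may assume that the maximum is strict. Define
\[
\hat N_v(X)=\sup_{X'}\Big(N_v(X')-\frac{|X-X'|^2}{2\eps}\Big),\qquad\hat M^\xi(Y)=\inf_{Y'}\Big(M^\xi(Y')+\frac{|Y-Y'|^2}{2\eps}\Big).
\]
Then $\hat N$ is weight-valued, being a supremum of weights. By duality the second formula also defines a weight-valued map $\hat M$. The function $\hat W(X,Y)=\tau(\hat N(X),\hat M(Y))$ tends uniformly to $W$ as $\eps\to0$, and $\hat W+(|X|^2+|Y|^2)/2\eps$ is convex by Lemma \ref{algebra}(c). By the theorems of Alexandrov and Jensen \cite[Theorem A.2, Lemma A.3]{CIL}, there is a set of positive measure, shrinking to $(X_0,Y_0)$ as $\eps\to0$, on which $\hat W$ is twice differentiable with
\[
|D(\hat W-\Psi)|\le\eps,\qquad D^2(\hat W-\Psi)\le\eps I.
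\]
A common adapted basis shows that at every point $\hat W$ equals one of the finitely many semiconvex functions $\hat N_v(X)-\hat M^\xi(Y)$. Two semiconvex functions have the same first and second derivatives almost everywhere on the set where they agree. We can therefore choose a point $(X,Y)$ of the above set at which $\hat W$ agrees to second order with some $\hat N_v-\hat M^\xi$.

Put $\hat p=D\hat N_v(X)$ and $\hat p'=D\hat M^\xi(Y)$. Let $X',Y'$ attain the supremum and infimum; they lie within $2\eps$ of $X,Y$. The viscosity inequalities give
\[
\op{tr}\big(a(\hat p)D^2\hat N_v(X)\big)-\op{tr}\big(a(\hat p')D^2\hat M^\xi(Y)\big)\ge b(Y',M^\xi(Y'),\hat p')-b(X',N_v(X'),\hat p).
\]
The left side is $\sum_kD^2\hat W[(\hat S_k,\hat T_k),(\hat S_k,\hat T_k)]$, where $\hat S=a(\hat p)^{1/2}a(p)^{-1/2}S$ and $\hat T=a(\hat p')^{1/2}a(p')^{-1/2}T$. Use $D^2\hat W\le D^2\Psi+\eps I$ and let $\eps\to0$.
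\end{proof}

\begin{lemma}\label{radial}
Let $|P|\le1$ and $G(Z,t)=\max_{|H|=t}\big(W(Z+H/2,Z-H/2)-P\cdot H\big)$. If $\psi\in C^2$ and $G-\psi$ has a local maximum at a point with $t>0$, then at that point
\begin{equation}\label{Gineq}
\Pu(D^2_{(Z,t)}\psi)+C\frac{|D_Z\psi|^2}{t}+\beta(3t+|G|)\ge0.
\end{equation}
\end{lemma}

\begin{proof}
Since $G$ is $2$-Lipschitz in $t$, we have $|\psi_t|\le2$. Let $H=t\omega$ attain the maximum, and apply Lemma \ref{sums} to $\Psi=P\cdot(X-Y)+\psi((X+Y)/2,|X-Y|)$. Here $p-p'=D_Z\psi$, and the sum in Lemma \ref{sums} equals
\[
\op{tr}(\mathbf BD^2\psi)+\frac{\psi_t}{t}\big|(I-\omega\omega^t)(S-T)\big|^2,\qquad\mathbf B=\begin{pmatrix}(S+T)/2\\ \omega^t(S-T)\end{pmatrix}\begin{pmatrix}(S+T)/2\\ \omega^t(S-T)\end{pmatrix}^t.
\]
Let $\sigma=a(p)^{1/2}$ and $\sigma'=a(p')^{1/2}$, so that $|\sigma-\sigma'|\le C|D_Z\psi|$. Choose the unit vector $f$ with $\sigma f=\gamma\omega$, $\gamma\ge\Lambda_0^{-1/2}$. We use the two pairs $(S,T)=(\sigma,\sigma')$ and $(S,T)=(\sigma,\sigma'(I-2ff^t))$; the second is the reflection coupling of \cite{LR}. For both, $|(I-\omega\omega^t)(S-T)|\le C|D_Z\psi|$. Up to errors $O(|D_Z\psi|)$, the two matrices $\mathbf B$ are $\op{diag}(\sigma^2,0)$ and $\op{diag}(\sigma(I-ff^t)\sigma,4\gamma^2)$. Their mean is thus uniformly positive if $|D_Z\psi|\le c$ for a small constant $c$, and in this case we average the two inequalities.

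If $|D_Z\psi|>c$, we use instead the $n\times2n$ matrices $S=(\sigma,0)$ and $T=(0,\sigma')$. Then $\mathbf B$ is uniformly positive and $|S-T|\le C|D_Z\psi|$. In either case \eqref{Gineq} follows from $|W|\le|G|+t$ and $|D_Z\psi|\le t+|D_Z\psi|^2/t$.
\end{proof}

\begin{lemma}\label{lipschitz}
Let $|P|\le1$, $\delta\ge0$ and $0\le\eps'\le\eps\le1$. Suppose that for $X,Y\in B_1$,
\[
W(X,Y)\le P\cdot(X-Y)+\delta|X-Y|+\eps,\qquad W(X,X)\le\eps'.
\]
Then $W(X,Y)\le P\cdot(X-Y)+(\delta+C(\eps+\beta))|X-Y|+\eps'$ for $X,Y\in B_{1/4}$.
\end{lemma}

\begin{proof}
We may assume $\eps>0$. Fix $Z_0\in B_{1/4}$ and $K\ge3\eps$. On $\{|Z-Z_0|\le1/4,\ 0\le t\le1/2\}$ put
\[
\psi=\eps'+\delta t+16\eps|Z-Z_0|^2+K(t-t^2/2).
\]
Then $G\le\psi$ on the boundary of this set. At a positive interior maximum of $G-\psi$ we would have $16\eps|Z-Z_0|^2\le G-\eps'\le2t$, so that $|D_Z\psi|^2\le128\eps t$ and $|G|\le2$. Then \eqref{Gineq} would give $K\le C(\eps+\beta)$. Hence $G\le\psi$ when $K$ is a larger multiple of $\eps+\beta$. Take $Z=Z_0$.
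\end{proof}

\begin{lemma}\label{thin}
There is $\kappa_0>0$ with the following property. Suppose $\beta\le\kappa_0$, $0<\eps\le\kappa_0$, $0\le W(X,X)\le\eps$ in $B_1$, and $W(X,X)=0$ outside a set of measure at most $\kappa_0$. Then $W(X,X)\le\eps/16$ in $B_{1/2}$.
\end{lemma}

\begin{proof}
Let $\eta=\eps/K$, with $K\ge1$ to be chosen. For $Z\in B_{3/4}$ put
\[
g(Z)=\frac1\eta\max_{|H|\le3\eta}\Big(W(Z+H/2,Z-H/2)-\frac{|H|^2}{2\eta}\Big).
\]
By the Lipschitz bounds, maximizers satisfy $|H|\le2\eta$, and $0\le g(Z)-W(Z,Z)/\eta\le1/2$. Suppose $g-\psi$ has a local maximum. Apply Lemma \ref{sums} to $\Psi=|X-Y|^2/2\eta+\eta\psi((X+Y)/2)$ with $S=a(p)^{1/2}$ and $T=a(p')^{1/2}$. Since $p-p'=\eta D\psi$, division by $\eta$ gives
\[
\Pu(D^2\psi)+C|D\psi|^2\ge-\beta(K+5).
\]
So for some $C_1=C_1(n,\Lambda_0)$, the function $f=e^{C_1g}$ satisfies $\Pu(D^2f)\ge-C_1\beta(K+5)f$. Also $f\le e^{C_1(K+1)}$ everywhere, and $f\le e^{C_1/2}$ outside a set of measure at most $\kappa_0$. The local maximum principle \cite[Theorem 4.8(2)]{CC} bounds $\sup_{B_{1/2}}f$ by a constant times the sum of $\|f\|_{L^1(B_{3/4})}$ and the $L^n$ norm of the right side. Hence $g\le C_2(n,\Lambda_0)$ in $B_{1/2}$, provided $\kappa_0$ is small in terms of $K$. Choose $K=16\max\{C_2,1\}$.
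\end{proof}

\begin{lemma}[Splitting]\label{split}
For every $\gamma>0$ there is $\eps_*=\eps_*(n,q,\Lambda_0,\gamma)>0$ with the following property. Let $V=\bigoplus V_j$. Let $\ell_j$ be affine functions whose gradients satisfy $|P_j|\le1$ and $|P_i-P_j|\ge\gamma$ for $i\ne j$. Put $L_v=\max\{\ell_j:\pi_jv\ne0\}$. If $N$ is a $1$-Lipschitz solution of an equation in $\mathcal E(\eps_*)$ and $\|N-L\|\le\eps_*$ in $B_1$, then $N$ splits along $\bigoplus V_j$ in $B_{1/2}$.
\end{lemma}

\begin{proof}
After translating, rescaling and halving $\eps_*$, it suffices to show that $N(0)$ splits. Let $N^{(k)}(X)=8^kN(8^{-k}X)$ and
\[
W_{j,k}(X,Y)=\tau\big(N^{(k)}(X)|_{V_j},\pi_jN^{(k)}(Y)\big).
\]
The preceding lemmas apply to $W_{j,k}$ with $\beta=8^{-k}\eps_*$, and $W_{j,k}(X,X)\ge0$. We claim that for all $j$ and $k$,
\begin{equation}\label{iterate}
W_{j,k}(X,Y)\le P_j\cdot(X-Y)+\delta_k|X-Y|+\eps_k\quad\text{for }X,Y\in B_1,
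\end{equation}
where $\eps_k=2^{1-k}\eps_*$, $\delta_0=0$ and $\delta_{k+1}=\delta_k+C\eps_k$. In particular $\delta_k\le4C\eps_*$. The case $k=0$ follows from the hypothesis.

Assume \eqref{iterate} for some $k$. Using it at $(X,0)$ and $(0,X)$, we get
\[
|N^{(k)}_v(X)-N^{(k)}_v(0)-P_j\cdot X|\le\delta_k+\eps_k\quad\text{for }v\in V_j\setminus\{0\}.
\]
By Lemma \ref{algebra}(b), $N^{(k)}(X)$ splits unless $X$ lies in one of the slabs
\[
|(P_i-P_j)\cdot X+s-s'|\le2(\delta_k+\eps_k),\qquad i\ne j,\quad s,s'\in\op{spec}N^{(k)}(0).
\]
There are at most $q^4$ such slabs, so for small $\eps_*$ they cover measure at most $\kappa_0$ in $B_1$. Outside them $W_{j,k}(X,X)=0$. Lemma \ref{thin} gives $W_{j,k}(X,X)\le\eps_k/16$ in $B_{1/2}$. Lemma \ref{lipschitz}, rescaled to $B_{1/2}$, then gives
\[
W_{j,k}(X,Y)\le P_j\cdot(X-Y)+(\delta_k+C\eps_k)|X-Y|+\eps_k/16\quad\text{for }X,Y\in B_{1/8}.
\]
This is \eqref{iterate} for $k+1$. Therefore $W_{j,0}(0,0)=0$ for all $j$, and $N(0)$ splits by Lemma \ref{algebra}(a).
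\end{proof}

\section{Existence of Lipschitz solutions}

We return to the operator $Q$ and the domain $\Omega$ of Theorem \ref{main}. We first record the standard barriers for convex domains (compare \cite[Sections 10.2 and 14.2]{GT}).

\begin{lemma}\label{barrier}
For each $K\ge1$ there is $K_1$ such that the following hold whenever $\|\psi\|_{C^2(\R^n)}\le K$ and $X_0\in\partial\Omega$.

(a) Every bounded scalar subsolution $u\in C^0(\overline\Omega)$ with $u\le\psi$ on $\partial\Omega$ satisfies $u\le K_1$ and $u(X)\le\psi(X_0)+K_1|X-X_0|$.

(b) There is a $K_1$-Lipschitz scalar subsolution $w$ with $|w|\le K_1$, $w\le\psi$ on $\partial\Omega$ and $w(X_0)=\psi(X_0)$.
\end{lemma}

\begin{proof}
Let $s$ be the distance to the supporting hyperplane at $X_0$, so that $0\le s\le R=\op{diam}\Omega'$ in $\Omega$. Put $\alpha=\beta_0+1$ and $w_0=K+\alpha(e^{\alpha R}-e^{\alpha s})$. By \eqref{structure}, $\pm Q(\pm w_0)\le-\lambda$.

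Next let $f(s)=\nu^{-1}\log(1+\kappa s)$, and define $s_0$ by $f(s_0)=K+1+\sup w_0$. Then $f''=-\nu f'^2$, and $f'\ge K+1$ on $[0,s_0]$ if $\kappa$ is large in terms of $\nu$. For $w_\pm=\psi\pm f(s)$ we then have $1\le|Dw_\pm|\le2f'$. So \eqref{structure} gives $\pm Qw_\pm\le\lambda f'^2(C(n)K\beta_0-\nu)\le-\lambda$ on $\{s\le s_0\}$, once $\nu$ is fixed large.

These functions have bounded $C^2$ norms. Hence $w_0$ and $w_+$ remain strict supersolutions after adding $\eps(1+|X|^2)^{1/2}$ with $\eps>0$ small. Since $B$ is non-increasing in $z$, the difference between a subsolution and a $C^2$ strict supersolution has no positive interior maximum. Letting $\eps\to0$, we get $u\le w_0$ in $\Omega$ and then $u\le w_+$ where $s\le s_0$. This proves (a). For (b), take $w=\max\{w_-,-w_0\}$ where $s\le s_0$ and $w=-w_0$ elsewhere.
\end{proof}

\begin{lemma}\label{perron}
For every framing $\Phi$ there is a bounded Lipschitz weight-valued map $N$ on $\overline\Omega$ that is a solution in $\Omega$ and equals $\Phi$ on $\partial\Omega$.
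\end{lemma}

\begin{proof}
Let $\mathcal S$ be the set of bounded weight-valued subsolutions $M$, continuous on $\overline\Omega$, with $M\le\Phi$ on $\partial\Omega$. We show that $N=\sup\mathcal S$ has the required properties.

Fix $X_0\in\partial\Omega$ and the basis $E$ of Definition \ref{framing}. Near $X_0$ we have $\Phi_{e_l}=\Phi^{e_l^*}=\varphi_l$, and everywhere these functions are bounded by $\sup|\varphi|$. With a cutoff function we obtain $\psi_l^\pm$, bounded in $C^2(\R^n)$ independently of $X_0$, such that $\psi_l^-\le\Phi^{e_l^*}\le\Phi_{e_l}\le\psi_l^+$ on $\partial\Omega$, with equality at $X_0$. Lemma \ref{barrier}(a), applied to $M_{e_l}$, and \eqref{sandwich} give
\begin{equation}\label{upper}
M\le K_1,\qquad M(X)\le\Phi(X_0)+K_1|X-X_0|\qquad\text{for all }M\in\mathcal S.
\end{equation}
Let $w_l$ be given by Lemma \ref{barrier}(b) for $\psi_l^-$. Each component of $[E;w_l]$ is a maximum of subsolutions, so $[E;w_l]\in\mathcal S$ by \eqref{sandwich}. A supremum of subsolutions is a subsolution if it is continuous \cite[Lemma 4.2]{CIL}. Taking the supremum over $X_0$, we obtain a $K_1$-Lipschitz map $\underline N\in\mathcal S$ equal to $\Phi$ on $\partial\Omega$. Thus $N$ is bounded and $N=\Phi$ on $\partial\Omega$.

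We next use the classical translation argument. Let $M\in\mathcal S$, $h\ne0$ and $U=\Omega\cap(\Omega-h)$. By \eqref{upper} and the properties of $\underline N$, we have $M(X+h)\le\underline N(X)+K_1|h|$ on $\partial U$. So the map equal to $\max\{\underline N,M(\cdot+h)-2K_1|h|\}$ in $U$ and to $\underline N$ elsewhere belongs to $\mathcal S$. It follows that $N(X+h)\le N(X)+2K_1|h|$ whenever $X,X+h\in\overline\Omega$. Thus $N$ is Lipschitz and $N\in\mathcal S$.

Suppose some $N^\xi$ is not a supersolution. Then a $C^2$ function $\psi$ touches $N^\xi$ from below at some $X_1\in\Omega$ with $Q\psi(X_1)>0$. For small $r$ and $\eps$, the function $\psi'=\psi+\eps(r^2/2-|X-X_1|^2)$ is a subsolution in $B_r(X_1)$ and is less than $N^\xi$ near $\partial B_r(X_1)$. In $B_r(X_1)$, replace $N_v$ by $\max\{N_v,\psi'\}$ for every $v$ with $\xi(v)\ne0$. The result is still weight-valued, since each sublevel set is either unchanged or intersected with $\ker\xi$. It belongs to $\mathcal S$, and one of its components exceeds that of $N$ at $X_1$. This contradicts the definition of $N$.
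\end{proof}

Since $N$ is bounded and Lipschitz, only a compact set of arguments of the coefficients of $Q$ enters the viscosity inequalities, and we may modify the coefficients outside it. Thus, for a suitable $\Lambda_0$ and small $r$, the map $N(X_0+rX)/(2K_1r)$ is a $1$-Lipschitz solution of an equation in $\mathcal E(Cr)$. The local theory therefore applies to $N$.

\section{Regularity of solutions}

We begin with Theorem \ref{regularity}. The next proof uses an observation that Crandall and Evans \cite{CE} applied to infinity harmonic functions: a $\rho$-Lipschitz function $f$ on $\R^n$ with $f(s\omega)=\rho s$ for all $s\in\R$, where $|\omega|=1$, equals $\rho\,\omega\cdot X$. To see this, let $s\to\pm\infty$ in $|f(X)-\rho s|\le\rho|X-s\omega|$.

\begin{lemma}\label{blowup}
Let $N$ be a $1$-Lipschitz solution near $0$ of an equation in $\mathcal E(1)$, with $N_v(0)=0$ for all $v\ne0$. For some sequence $r_k\to0$, the maps $N(r_kX)/r_k$ converge locally uniformly to an affine map.
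\end{lemma}

\begin{proof}
Let $\rho$ be the limit as $r\to0$ of the Lipschitz constant of $N$ on $B_r$. Take $r_k\to0$ such that $N^{(k)}=N(r_k\,\cdot)/r_k$ converges to a map $N'$. This is a $\rho$-Lipschitz solution on $\R^n$ of an equation in $\mathcal E(0)$. Let $G_k$ and $G$ be the functions of Lemma \ref{radial} for the pairs $(N^{(k)},N^{(k)})$ and $(N',N')$, with $P=0$. On any fixed bounded set, $G_k\le\rho_kt$ with $\rho_k\to\rho$.

We claim that $G(0,t)=\rho t$ for all $t>0$. If not, there are $t_0,s,\kappa>0$ such that $G_k(Z,t_0)\le\rho_kt_0-\kappa$ for $|Z|\le2s$ and large $k$. For $|Z_0|\le s$, let $\chi=t-t_0|Z-Z_0|^2/s^2$, take $\phi$ as in \eqref{hopf}, and put $\psi=\rho_kt-\eps\phi$ on $U=\{\chi>0,\ t<t_0\}$. For small $\eps$ we have $G_k\le\psi$ on $\partial U$. In $U$ we have $|Z-Z_0|^2\le s^2t/t_0$, so $|D_Z\phi|^2\le Ct$. At an interior maximum of $G_k-\psi$, \eqref{Gineq} would give $-\eps+C\eps^2+Cr_k\ge0$, with $C$ independent of $\eps$, $k$ and $Z_0$. This is false for a fixed small $\eps$ and large $k$. Hence
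\[
G_k(Z_0,t)\le(\rho_k-\eps)t\quad\text{for }|Z_0|\le s,\ t\le t_0.
\]
So $N$ has Lipschitz constant less than $\rho$ near $0$. This contradiction proves the claim.

For each $t$ there is thus a unit vector $\omega_t$ with $\tau(N'(t\omega_t),N'(-t\omega_t))=2\rho t$. A basis adapted to both weights provides $v$ and $\xi$, with $\xi(v)=1$, such that both $N'_v$ and $(N')^\xi$ increase by $2\rho t$ from $-t\omega_t$ to $t\omega_t$. These functions are $\rho$-Lipschitz and vanish at $0$, so both equal $\rho s$ at $s\omega_t$ for $|s|\le t$. Let $t\to\infty$ along a sequence for which $v,\xi$ are constant and $\omega_t\to\omega$. By the observation above,
\[
N'_v=(N')^\xi=\rho\,\omega\cdot X\quad\text{on }\R^n.
\]
For $w\in\ker\xi$ we get $N'_{v+w}\ge N'_v$, and hence $N'_{v+w}=\max\{N'_v,N'_w\}$. So $N'$ splits along $\F v\oplus\ker\xi$, with linear first factor. By induction on $q$, some blow-up of the second factor at $0$ is affine. Then so is some blow-up of $N'$. By a diagonal argument it is a blow-up of $N$.
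\end{proof}

\begin{lemma}\label{dichotomy}
There is $r_*=r_*(n,q,\F,\Lambda_0)\in(0,1/2)$ such that every $N$ as in Theorem \ref{regularity} has one of the following properties in $B_{r_*}$:

(i) $N$ splits along a fixed nontrivial decomposition of $V$;

(ii) $N-P\cdot X$ is $\frac12$-Lipschitz for some $P$ with $|P|\le1$.
\end{lemma}

\begin{proof}
Suppose $N^{(k)}$ has neither property in $B_{1/k}$. By Lemma \ref{algebra}(b), consecutive elements of $\op{spec}N^{(k)}(0)$ differ by at most $2/k$. After subtracting constants and passing to a subsequence, the coefficients converge and $N^{(k)}$ converges to a solution as in Lemma \ref{blowup}. Let $L=[E;\ell_l]$ be an affine blow-up of this limit. The $\ell_l$ are linear and $|D\ell_l|\le1$.

Given $\eps>0$, there is $r\le\eps$ such that $\|N^{(k)}(rX)/r-L(X)\|\le\eps$ in $B_1$ for all large $k$. Take $\eps$ small in terms of $L$. If the $\ell_l$ are not all equal, group together the $e_l$ with equal $\ell_l$; Lemma \ref{split} gives (i) in $B_{r/2}$. If they are all equal, Lemma \ref{lipschitz} with $M=N$ and $\delta=\eps'=0$ gives (ii) in $B_{r/4}$. Either is a contradiction for large $k$.
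\end{proof}

\begin{proof}[Proof of Theorem \ref{regularity}]
We use induction on $q$. Choose $\mu$ no larger than the exponents for lower dimensions and such that $r_*^\mu\ge1/2$. Starting from $N^{(0)}=N$, apply \eqref{tilt} with $r=r_*$ as long as (ii) holds. This gives $1$-Lipschitz solutions
\[
N^{(k)}(X)=2^kr_*^{-k}\big(N(r_*^kX)-r_*^kP_k\cdot X\big),\qquad P_0=0,\quad|P_{k+1}-P_k|\le2^{-k}.
\]
If the process never stops, \eqref{taylor} holds with $L=N(0)+(\lim P_k)\cdot X$. This is always the case for $q=1$.

Otherwise some $N^{(k)}$ splits in $B_{r_*}$. The induction hypothesis for its factors gives \eqref{taylor} for $N^{(k)}$ in $B_{r_*}$, with an affine map that is necessarily $1$-Lipschitz. The estimate then holds in $B_1$ with a larger constant. Since $2^{-k}r_*^{-k\mu}\le1$, scaling back gives \eqref{taylor} for $N$ in $B_{r_*^k}$. If $j<k$ and $r_*^{j+1}\le|X|<r_*^j$, note that $N-P_j\cdot X$ and $L-P_j\cdot X$ agree at $0$ and are $2^{1-j}$-Lipschitz in $B_{r_*^j}$. So $\|N(X)-L(X)\|\le2^{2-j}|X|\le C|X|^{1+\mu}$. This proves \eqref{taylor}.

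We may apply \eqref{taylor} at every point, so $\op{spec}N$ has a jet everywhere. Suppose two $q$-tuples of affine functions have unordered values within $\eps$ of each other on a ball of radius $r$. Then one permutation matches the values on at least a fraction $1/q!$ of the ball. The affine functions it pairs differ by at most $C\eps$ on the ball, and their gradients by at most $C\eps/r$. It follows that jets are unique, and that jets at points a distance $r$ apart differ locally by at most $Cr^\mu$.
\end{proof}

We note two consequences. First, a Lipschitz scalar solution is $C^{1,\mu}$, so it is a viscosity solution of a linear equation with H\"older coefficients. It is therefore $C^2$, with the usual interior Schauder estimates. Second, if the $q$ points of the jet of $\op{spec}N$ at $X_0$ are not all equal, then
\begin{equation}\label{jetsplit}
\text{$N$ splits near $X_0$ into solutions of lower rank whose jets at $X_0$ are disjoint.}
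\end{equation}
This follows from Lemma \ref{algebra}(b) if the values at $X_0$ are not all equal, and from \eqref{taylor} and Lemma \ref{split} if they are.

We now turn to the equation satisfied by the spectrum.

\begin{lemma}\label{weakform}
Let $N$ be a Lipschitz subsolution for $Q$, and let $u_1\le\dots\le u_q$ be its spectrum. Then the left side of \eqref{weak} is nonpositive for $\zeta\ge0$. If $N$ is a solution, then \eqref{weak} holds. In place of \eqref{structure}, it suffices here that $DA(P)$ is nonnegative definite for $|P|\le\op{Lip}N$.
\end{lemma}

\begin{proof}
For a scalar Lipschitz function $f$ put
\[
F[f]=\zeta(X,f)A(Df),\qquad h[f]=A(Df)\cdot D(\zeta(X,f))-B(f,Df)\zeta(X,f).
\]
Suppose first that every $N_v$ is semiconvex. Then $F[N_v]\in BV$ and $QN_v\ge0$ almost everywhere. For the mollifications $f$ of $N_v$ we have $\op{div}F[f]=h[f]+\zeta(X,f)Qf$, and the functions $Qf$ are uniformly bounded below and converge almost everywhere to $QN_v$. By Fatou's lemma, $\op{div}F[N_v]\ge h[N_v]$ as measures.

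For a basis $E$ put $F_E=\sum_lF[N_{e_l}]$ and $h_E=\sum_lh[N_{e_l}]$, so that $\op{div}F_E\ge h_E$. Put also $F=\sum_lF[u_l]$ and $h=\sum_lh[u_l]$. Let $\Omega_E$ be the set where $E$ is adapted to $N$. Lipschitz functions have equal gradients almost everywhere where they agree, so $F=F_E$ and $h=h_E$ almost everywhere on $\Omega_E$. Any two points lie in a common $\Omega_E$. Thus, for $X,Y$ outside a null set,
\begin{equation}\label{pair}
(F-F_E)(X)=(F-F_E)(Y)=0\quad\text{for some }E.
\end{equation}
In particular $|F(X)-F(Y)|\le\sum_E|F_E(X)-F_E(Y)|$, and so $F\in BV$.

By the Federer--Vol'pert theorem \cite[Theorem 3.78]{AFP}, at $\mathcal H^{n-1}$-almost every point the vector $(F-F_E)_E$ has approximate limits from the two sides of some hyperplane. By \eqref{pair}, both limits of some $F-F_E$ are zero. So the sets $G_E$ on which $F-F_E$ has approximate limit zero cover $\Omega$ up to an $\mathcal H^{n-1}$-null set, and such a set is null for $|DF|$. By locality of the derivative \cite[Proposition 3.92, Remark 3.93]{AFP}, $DF=DF_E$ on $G_E$. The singular part of $\op{div}F$ is therefore nonnegative. Almost every point of $\Omega_E$ lies in $G_E$, so the absolutely continuous part is at least $h$. Since $F$ has compact support, $\int h\le0$.

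In general, apply this to the sup-convolutions $\hat N$ from the proof of Lemma \ref{sums}, along a sequence $\eps\to0$. On compact subsets they are subsolutions for small $\eps$, because $B$ is non-increasing in $z$, and their Lipschitz constants do not exceed that of $N$. Moreover $D\hat N_v\to DN_v$ wherever $N_v$ is differentiable. A basis adapted to $\hat N(X)$ for infinitely many $\eps$ is adapted to $N(X)$. Hence the integrands converge almost everywhere, and we conclude by dominated convergence.

For a solution, the dual of $N$ is a subsolution for $u\mapsto-Q(-u)$ with spectrum $\{-u_l\}$. This gives the opposite inequality for $\zeta\ge0$, and \eqref{weak} follows by linearity.
\end{proof}

\begin{lemma}\label{sheets}
Let $N$ be a Lipschitz solution for $Q$. If $\op{spec}N=\{u_1,\dots,u_q\}$ on a ball, with $u_l\in C^1$, then each $u_l$ is a $C^2$ solution.
\end{lemma}

\begin{proof}
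We use induction on $q$, the case $q=1$ being known. Let $\Sigma$ be the set where all $(u_l,Du_l)$ coincide. Off $\Sigma$ the assertion follows from \eqref{jetsplit}. We work near a point $X_0\in\Sigma$. Put $p=(Du_l-Du_1)_{l=1}^q$ and $d=\op{dist}(\cdot,\Sigma)$. Theorem \ref{regularity} and the scalar estimates give $|p|\le Cd^\mu$ and $|D^2u_l|\le C/d$.

We first show that $Dp$ is square integrable off $\Sigma$ (compare \cite{SW2} for $q=2$). There, with $a_l=DA(Du_l)$ and $B_l=B(u_l,Du_l)$, we have weakly
\begin{align*}
\op{div}(a_lDD_ku_l)&=-D_kB_l,\\
\op{div}(a_1Dp_{lk})&=-\op{div}\big((a_l-a_1)DD_ku_l\big)-D_k(B_l-B_1).
\end{align*}
Let $\zeta$ be a cutoff function equal to $1$ near $X_0$, on whose support $|Du_l-Du_l(X_0)|\le\eps$ for all $l$. For $s>0$ let $\chi=\min\{1,|p|/s\}^{3/\mu}$, and put
\[
I=\int\zeta^2\chi|Dp|^2,\qquad J=\int\zeta^2\chi|p|^2\sum_l|D^2u_l|^2,
\]
with integrals over the complement of $\Sigma$. Test the first equation with $\zeta^2\chi|p|^2(D_ku_l-D_ku_l(X_0))$ and the second with $\zeta^2\chi p_{lk}$, and sum over $k,l$. Since $\chi\le C_sd^3$, the integrals are finite and these tests are justified by cutting off near $\Sigma$. In the second test, the principal term containing $D\chi$ is nonnegative because $\chi$ increases with $|p|$. Also $|p||D\chi|\le C\chi|Dp|$ and $|a_l-a_1|\le C|p|$. Cauchy's inequality gives
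\[
J\le C\eps^2I+C_\zeta,\qquad I\le CJ+C_\zeta,
\]
with constants independent of $s$ and with $C$ independent of $\zeta$. Fix $\eps$ small and let $s\to0$. As $Dp=0$ almost everywhere on $\{p=0\}$, this proves the claim.

Now let $g=|p|+\sum_l|u_l-u_1|$, so that $\Sigma=\{g=0\}$ and $Dg$ is integrable off $\Sigma$ near $X_0$. The function $\eta_s=\min\{1,(2-g/s)_+\}$ is locally Lipschitz and equals $1$ near $\Sigma$. The function $u^+=\max_lu_l=\max_vN_v$ is a scalar subsolution, so $Qu^+\ge0$ weakly by Lemma \ref{weakform} with $q=1$. Moreover $|u^+-u_1|+|Du^+-Du_1|\le g$ almost everywhere. For a test function $\zeta\ge0$ supported near $X_0$,
\[
\langle Qu_1,\zeta\rangle=\langle Qu_1,\eta_s\zeta\rangle\ge\langle Qu_1-Qu^+,\eta_s\zeta\rangle\ge-Cs-C\int_{\{s<g<2s\}\cap\op{spt}\zeta}|Dg|.
\]
The right side tends to $0$ with $s$. The supersolution $\min_lu_l=\min_\xi N^\xi$ gives the opposite inequality in the same way. So $u_1$, and likewise each $u_l$, is a $C^1$ weak solution. It is $C^2$ by the standard regularity theory.
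\end{proof}

\begin{lemma}\label{boundary}
Let $N$ be the solution of Lemma \ref{perron}. Suppose $\varphi$ is transverse at $X_0\in\partial\Omega$, and let $E$ be the basis of Definition \ref{framing}. Then $E$ is adapted to $N(X)$ for all $X\in\overline\Omega$ near $X_0$.
\end{lemma}

\begin{proof}
Take $X_0=0$, with inner normal along the $X_n$-axis. Let $d$ be the signed distance to $\partial\Omega$, positive inside, and extend the $\varphi_l$ to $C^2$ functions near $0$. By Lemma \ref{algebra}(b), $N$ splits near $0$ according to the distinct values $\varphi_l(0)$. We may therefore assume that these values are all equal, so that the tangential gradients at $0$ are distinct. Put $\overline u_l=N_{e_l}$ and $\underline u_l=N^{e_l^*}$. Then $\underline u_l\le\overline u_l$, and both equal $\varphi_l$ on $\partial\Omega$ near $0$. Let
\[
\overline\alpha_l=\limsup_{X\to0}\frac{\overline u_l-\varphi_l}{d},\qquad\underline\alpha_l=\liminf_{X\to0}\frac{\underline u_l-\varphi_l}{d}.
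\]

We first show, by an argument familiar from free boundary problems \cite[Chapter 11]{CS}, that
\begin{equation}\label{expand}
\overline u_l=\varphi_l+\overline\alpha_ld+o(|X|),\qquad\underline u_l=\varphi_l+\underline\alpha_ld+o(|X|).
\end{equation}
It suffices to treat $w=\overline u_l-\varphi_l$, which is Lipschitz and satisfies $\Pu(D^2w)\ge-C$. For $r_k\to0$ put $w_k=w(r_k\,\cdot)/r_k$ and $d_k=d(r_k\,\cdot)/r_k$; then $d_k\to X_n$ locally in $C^2$. If \eqref{expand} fails, there are such a sequence, a point $Y$ with $Y_n>0$, constants $s,\kappa>0$ and numbers $\alpha_k\to\overline\alpha_l$ with
\[
w_k\le\alpha_kd_k\ \text{ in }B_{2|Y|}\cap r_k^{-1}\Omega,\qquad w_k\le\alpha_kd_k-\kappa\ \text{ in }B_s(Y).
\]
Let $\pi(X)=X-X_nY/Y_n$. For $X'\in r_k^{-1}\Omega$ put
\[
\chi=d_k-K'|\pi(X-X')|^2,\qquad U=\{X\in B_{2|Y|}:\chi>0,\ X_n<Y_n\}.
\]
Fix $K'$ large and $s'$ small. For $|X'|<s'$ and large $k$, we have $X'\in U$ and $\partial U\subset B_{2|Y|}\cap(\{\chi=0\}\cup B_s(Y))$. Also $Y\cdot D\chi=Y\cdot Dd_k\ge Y_n/2$. Take $\phi$ as in \eqref{hopf}. For a fixed small $\eps$ and large $k$, the maximum principle gives $w_k\le\alpha_kd_k-\eps\phi$ in $U$. In particular $w_k(X')\le(\alpha_k-\eps)d_k(X')$ for all such $X'$. This contradicts the definition of $\overline\alpha_l$ and proves \eqref{expand}.

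Choose a tangent vector at $0$ along which the $\varphi_l$ have distinct derivatives, and tilt it slightly to a vector $Y$ with $Y_n>0$. By \eqref{expand}, the numbers $\overline u_l(rY)$ are distinct for small $r>0$. By Lemma \ref{algebra}(b), $E$ is adapted to $N(rY)$, so $\overline u_l(rY)=\underline u_l(rY)$. Hence $\overline\alpha_l=\underline\alpha_l=:\alpha_l$. The definitions of these numbers and the inequality $\underline u_l\le\overline u_l$ now give the stronger expansions
\[
\overline u_l=\varphi_l+\alpha_ld+o(d),\qquad\underline u_l=\varphi_l+\alpha_ld+o(d)\qquad\text{as }X\to0.
\]
Let $X'\to0$ in $\Omega$ and $r=d(X')/2$. By \eqref{sandwich}, on $B_r(X')$ the map $N$ is within $o(r)$ of an affine map $[E;\ell_l]$ whose gradients are the fixed distinct vectors $D(\varphi_l+\alpha_ld)(0)$. Lemma \ref{split} shows that $E$ is adapted to $N(X')$ when $X'$ is close to $0$.
\end{proof}

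\begin{proof}[Proof of Theorem \ref{main}]
Let $\tilde u=\op{spec}N$, with $N$ from Lemma \ref{perron}. By Theorem \ref{regularity}, $\tilde u\in C^{1,\mu}(\Omega)$. The number of distinct values of $\tilde u$ is lower semicontinuous and bounded, so it is locally constant on a dense open set. There $N$ splits into factors each having a single value, and these values are scalar solutions. So $\mathcal B_{\tilde u}$ is nowhere dense.

Off $\mathcal B_{\tilde u}$ the local sheets are $C^2$ solutions by Lemma \ref{sheets}. The difference of two such solutions satisfies a linear elliptic equation with $C^1$ leading coefficients and locally bounded lower order coefficients, so it has the unique continuation property \cite{AKS}. Two decompositions of $\tilde u$ on a ball agree, after a permutation, on some open set, and hence on the ball. The germs of sheets thus form a covering of $\Omega\setminus\mathcal B_{\tilde u}$, with locally constant multiplicities. This proves (a). Part (b) is Lemma \ref{weakform}.

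In (c), Lemma \ref{boundary} shows that $u_l=N_{e_l}=N^{e_l^*}$ is a Lipschitz scalar solution with boundary values $\varphi_l$. After flattening the boundary, $u_l-\varphi_l$ satisfies a uniformly elliptic equation with bounded right side and zero boundary values. Krylov's estimate \cite[Theorem 9.31]{GT} and the interior estimates give $u_l\in C^{1,\mu}$ up to the boundary, after decreasing $\mu$ by an amount independent of the point.

For (d), let $v(P)=(1+|P|^2)^{1/2}$ and $A(P)=P/v(P)$. The first variation of the graph along the vertical field $\zeta\partial_z$ is the left side of \eqref{weak}. The first variation along $\zeta\partial_k$ is the same expression with $A^i$ replaced by $v\delta_{ik}-P_kA^i$. Fix $K>\op{Lip}N$ and put $A_k^i=(P_k+K)A^i-v\delta_{ik}$. For $C^2$ functions,
\[
\op{div}A_k(Du)=(D_ku+K)\op{div}A(Du).
\]
So $N$ is also a solution for this operator, and Lemma \ref{weakform} gives \eqref{weak} with $A_k$ in place of $A$. Subtracting this from $K$ times \eqref{weak} shows that the horizontal variations vanish as well.
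\end{proof}

\section{Existence of framings and of branch points}

\begin{lemma}\label{color}
Suppose a map $c:\Gamma\to\{1,\dots,k\}$ is injective on each fiber. Suppose also that, for some $\kappa>0$, the value of $\varphi$ at each discontinuity point of $c$ exceeds its other values on the same fiber by at least $\kappa$. Then $\varphi$ is framed, and so are all data within $\kappa/3$ of $\varphi$ in the supremum norm.
\end{lemma}

\begin{proof}
Take distinct elements $x_1,\dots,x_k$ of a finite field $\F$, and put $v_j=(1,x_j,\dots,x_j^{q-1})\in\F^q$. Any $q$ of these vectors form a basis. If $\gamma_1,\dots,\gamma_q$ is the fiber over $X$, put
\[
\Phi(X)=[(v_{c(\gamma_l)});\varphi(\gamma_l)].
\]
On a connected piece of $\partial\Omega$ whose size is small in terms of $\kappa$ and $\sup|D\varphi|$, a sheet on which $c$ is not constant is strictly the highest throughout. There is at most one such sheet. A weight $[E;t_l]$ does not depend on the basis vector carrying the largest $t_l$, since it takes that value on every vector outside the span of the others. So one basis serves on the whole piece, and $\Phi$ is a framing. Nearby data satisfy the same hypothesis with $\kappa/3$.
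\end{proof}

We refer to $c$ as a coloring.

\begin{proof}[Proof of Theorem \ref{peaks}]
Apply Lemma \ref{color} with $c=j$ on $\{\theta_j(y)\le\theta<\theta_{j+1}(y)\}$. This is injective on fibers because $\theta_{j+1}-\theta_j<2\pi$.

Suppose $\varphi$ is transverse along $\partial B^2_1(0)\times\{y\}$ and $\mathcal B_{\tilde u}$ misses the disk. By Theorem \ref{main}(c), it also misses the product of the disk with a small ball about $y$. By (a), $\tilde u$ has a single-valued sheet there. Near each point of the circle this sheet coincides with exactly one of the sheets in (c). It therefore defines a continuous section of $\Gamma$ over the circle. This is impossible, since the covering is connected and $q\ge2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sym}]
If $\varphi$ is independent of $y$, transversality gives an angle $\theta_1$ at which $\varphi$ strictly exceeds the other sheets. Use the coloring above with $\theta_j=\theta_1+2\pi q(j-1)/k$.

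In the second case put $f(\theta,y)=\varphi(\theta,y)-\varphi(\theta+2\pi,y)$. Zero is a regular value of $f$, and $f(\theta+2\pi/k,y)=-f(\theta,y)$ because $k$ is odd. Suppose a component of $\{f\le0\}\subset\Gamma$ contains a whole fiber. Then there is an arc in $\R^2$ whose endpoints differ by $(2\pi j,0)$, with $j$ odd, and on whose interior $f<0$. The universal chord theorem \cite{Hopf} states that a plane arc with a horizontal chord of length $s$ has horizontal chords of all lengths $s/i$, $i\in\mathbb N$. So two points of the arc differ by $(2\pi/k,0)$. As $f$ has opposite values at these points, both must be endpoints, which is absurd. Thus no component contains a fiber.

There are finitely many components up to translation by the period. Passing to a multiple $\rho$ of the period, we may assume that each is either $\rho$-periodic or has extent less than $\rho$ in $y$. Then on the torus $\Gamma/\rho\mathbb Z$ no component of $\{f\le0\}$ contains a fiber. By compactness the same holds for $\{f\le\kappa\}$ with $\kappa>0$ small. Give distinct colors to the finitely many components of this set, and one more color to $\{f>\kappa\}$. Lemma \ref{color} applies.
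\end{proof}

\begin{proof}[Proof of Corollary \ref{sharp}]
The sheets cross at an odd number $k$ of points of the circle. Suppose $k\ge3$. Choose one $\theta_j$ in each interval where $\varphi(\theta)>\varphi(\theta+2\pi)$. Any three consecutive intervals between crossings have total length at most $2\pi$, so $\theta_{j+1}-\theta_j<2\pi$. Thus Theorem \ref{peaks} applies and gives a solution.

It remains to show that there is no solution when $k=1$. Suppose $\tilde u=\{u_1,u_2\}$ is one, and let $w=\pm(u_1-u_2)$. Near a point where the two jets differ, $\tilde u$ is a pair of $C^1$ functions. Hence the continuous function $F=(\partial_zw)^2$ is holomorphic where it does not vanish, and so on all of $B_1$ by Rad\'o's theorem. It is nonzero at the boundary crossing. Near an interior zero of $w$ we therefore have $w=\pm\op{Re}\zeta^{j/2}$ in some conformal coordinate $\zeta$, with $j\ge2$. Near the boundary crossing, $\{w=0\}$ is a single arc. So $\{w=0\}$ is a finite graph with exactly one vertex of valence one, and it must contain a cycle. The subharmonic function $|w|$ vanishes inside the cycle. This forces $F\equiv0$, a contradiction.
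\end{proof}

\begin{proof}[Proof of Corollary \ref{extra}]
Work over $\F_2$. At $\theta=0$, attach a basis vector $e_0$ to the new sheet and a basis vector $e_l$ to $\varphi(\theta+2\pi l,y)$, $1\le l\le q$. Carry these vectors along as $\theta$ increases to $2\pi$. Adding the vector of a lower sheet to that of a higher sheet does not change the weight they define.

In each of its $q+1$ periods, the new sheet is in turn the highest, the lowest and the highest. If $a$ is its vector and $b$ is that of sheet $l$, we can accordingly make the changes
\[
(a,b)\to(a+b,b)\to(a+b,a)\to(b,a).
\]
Make this exchange for $l=1,q,q-1,\dots,1$ in the successive periods. At $\theta=2\pi$ the new sheet again carries $e_0$, and sheet $l$ carries $e_{l+1}$, where $e_{q+1}=e_1$. This matches the assignment at $\theta=0$, so the weights form a framing.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sphere}]
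Let $h$ be the single-valued solution of the minimal surface equation in $B_1$ with boundary values $X_n^2$. By the strong maximum principle, $h$ has a positive minimum on the closed diameter along the $X_n$-axis. Let $c>0$ be smaller than this minimum. The data $\pm(X_n^2-c)$ are transverse. Give color $3$ to the sheet $X_n^2-c$. On the sheet $c-X_n^2$, use color $1$ where $X_n\ge0$ and color $2$ where $X_n<0$. Lemma \ref{color} gives a framing invariant under $O(n-1)$. The Perron solution $N$ has the same invariance, and the branch set of $\tilde u=\op{spec}N$ is compact by Theorem \ref{main}(c). It suffices to show that it is not contained in the axis.

Suppose it lies in a compact segment $I\subset B_1$ of the axis. Since $B_1\setminus I$ is simply connected, $\tilde u$ consists there of two Lipschitz solutions, with boundary values $\pm(X_n^2-c)$. They are weak solutions across $I$, because $\mathcal H^{n-1}(I)=0$. By uniqueness they equal $\pm(h-c)$. The two values of $N$ are then distinct along the closed diameter. The line in $V$ on which $N$ takes its smaller value is therefore constant along it. But this line is $\F v_1$ at one pole and $\F v_2$ at the other, a contradiction.
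\end{proof}

\end{document}
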